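\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=23truemm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\wG}{\widetilde{G}}
\newcommand{\wJ}{\widetilde{J}}
\newcommand{\wO}{\widetilde{\Omega}}

\title{Metaplectic groups and Drinfeld modular forms of fractional weight}
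\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theory of Drinfeld modular forms has been developed in integral weight, and the function $cz+d$ has no roots on Drinfeld's upper half plane.
In this paper we classify the continuous projective factors of automorphy for $\SL_n(F)$ on the Drinfeld space, over any non-archimedean local field $F$ with residue field of order $q$.
Their weights are exactly the multiples of $1/(q-1)$, and their central extensions are exactly the tame metaplectic covers.
Over a global function field, this leads to Drinfeld modular forms of fractional weight, and of half-integral weight in odd characteristic.
We construct theta series and Hecke operators, determine the possible denominators of the weights in rank at least three, and compute the ring of forms of level one over $\F_q[T]$.
\end{abstract}

\tableofcontents

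\section{Introduction}
\subsection*{Background \& Main results}
In 1964, Weil \cite{weil} explained the transformation law of theta series by means of the metaplectic group.
In 1973, Shimura \cite{shi} built the theory of modular forms of half-integral weight on the factor of automorphy $\sqrt{cz+d}$.
The function field counterpart of holomorphic modular forms was developed by Goss \cite{goss} and Gekeler \cite{gek88}, and extended to arbitrary rank by Basson--Breuer--Pink \cite{bbp}.
These Drinfeld modular forms have integral weight, and there is an evident obstacle to any other weight: for $c\neq0$, the function $cz+d$ is not a proper power of a holomorphic function on Drinfeld's upper half plane.
The same obstacle is present over $p$-adic fields.
This leaves the following problem, of which we know no earlier solution.
\begin{quote}
Does a metaplectic group act on a line bundle of fractional weight on the Drinfeld space?
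Are there Drinfeld modular forms of half-integral weight, with theta series and Hecke operators?
\end{quote}
Our aim is to answer both questions in every rank.

Let us recall the closest earlier results.
Equivariant bundles with connection on Drinfeld spaces were studied, for linear groups, by Ardakov--Wadsley \cite{aw} and Taylor \cite{tay}.
Gekeler \cite{gek97} determined the roots that can be extracted from the quotients $\Delta(z)/\Delta(az)$ of the Drinfeld discriminant, and Papikian--Wei \cite{pw} treated higher rank.
Those roots have weight zero.

Let $F$ be a non-archimedean local field with residue field of order $q$, and $C$ the completion of an algebraic closure of $F$.
Let $n\geq2$, and put $G=\SL_n(F)$.
The Drinfeld space $\Omega$ is the complement of the $F$-rational hyperplanes in $\mathbb{P}^{n-1}(C)$.
A \emph{projective factor} is a function $J\colon G\times\Omega\to C^\times$, continuous in the first variable and holomorphic in the second, such that
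\begin{equation*}
    J(g,g'z)J(g',z)/J(gg',z)
\end{equation*}
does not depend on $z$.
Two projective factors are \emph{equivalent} if their quotient has the form $b(g)u(gz)/u(z)$, with $b(g)\in C^\times$ and $u\in\cO(\Omega)^\times$.
The usual factor is $j(g,z)=(gz)_n/z_n$, in homogeneous coordinates.
We say that $J$ has \emph{weight} $r\in\Q$ if $J^m$ is equivalent to $j^{mr}$ for some $m\geq1$ with $mr\in\Z$.
Let $\wG$ be the metaplectic cover of $G$ by $\mu_{q-1}$, normalized as in \S\ref{subsec:metap}.
The first main result (Theorems \ref{thm:weights} and \ref{thm:cover}) is:
\begin{theorem}\label{thm:main1}
    \begin{enumerate}[(1)]
        \item Every projective factor has a unique weight, and the set of weights is $\frac{1}{q-1}\Z$.
              Each weight is taken by exactly $(q^n-1)/(q-1)$ equivalence classes.
        \item A projective factor of weight $k/(q-1)$ can be rescaled, in a unique way, to a factor of automorphy for $\wG$.
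              Its value at a central element $\zeta\in\mu_{q-1}$ is then $\zeta^k$.
    \end{enumerate}
\end{theorem}
In particular, factors of weight $\frac12$ exist if and only if $q$ is odd, and they are genuine for the metaplectic double cover, as over the real numbers.
To prove Theorem \ref{thm:main1}, we use the description of $\cO(\Omega)^\times$ by $\Z$-valued measures on $\mathbb{P}^{n-1}(F)$.
Fractional weights come from measures which are $G$-invariant only modulo $\Z$.
Such measures are dual to coinvariant modules of the kind that Robertson \cite{rob} studied for discrete subgroups.

Now let $K$ be a global function field with constant field $\F$ of order $q_0$.
Let $F=K_\infty$ be its completion at a place $\infty$, and $A$ the ring of functions regular away from $\infty$.
An \emph{$\F$-lattice} is a discrete cocompact $\F$-subspace $\Lambda\subset F^n$.
We normalize covolumes so that $A^n$ has covolume $1$, and call $\Lambda$ \emph{arithmetic} if $aA^n\subset\Lambda\subset a^{-1}A^n$ for some nonzero $a\in A$.
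A form of fractional weight will be called modular, or cuspidal, if a power of it of integral weight is so (\S\ref{subsec:forms}).
The second main result (Proposition \ref{prop:theta} and Theorems \ref{thm:plucker} and \ref{thm:forms}) is:
\begin{theorem}\label{thm:main2}
    There is a factor $J_\theta$ of weight $1/(q_0-1)$, and for each $\F$-lattice $\Lambda$ of covolume $1$ there is a function $\theta_\Lambda\in\cO(\Omega)^\times$, well defined up to $\F^\times$, with the following properties.
    \begin{enumerate}[(1)]
        \item If $\tilde g\in\wG$ lies over $g$, then $\theta_\Lambda|\tilde g\in\F^\times\theta_{\Lambda g}$.
              If $\Lambda$ is arithmetic, then $\theta_\Lambda$ is a cusp form for a congruence subgroup.
        \item For $\Lambda$ between two fixed $\F$-lattices $\Lambda_-\subset\Lambda_+$, the function $\theta_\Lambda$ depends linearly on the Pl\"ucker vector of $\Lambda/\Lambda_-$.
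        \item For every $k\geq1$, the modular forms of all congruence levels for $J_\theta^k$ make up a nonzero representation of the preimage of $\SL_n(K)$ in $\wG$.
              The forms of each level make up a finite-dimensional space, on which Hecke operators act.
    \end{enumerate}
\end{theorem}
The $\theta_\Lambda$ are regularized Moore determinants.
By (2), exterior powers play for them the role which the Weil representation plays for classical theta series.
Two older ideas stand behind this.
The first is that the tame symbol arises from the infinite wedge representation (Arbarello--De Concini--Kac \cite{ack}).
The second is the relation between Drinfeld modules, infinite Grassmannians and $\tau$-functions (Drinfeld \cite{dri}, Anderson \cite{and}).

The third main result (Theorems \ref{thm:sharp} and \ref{thm:ring}) concerns the size of the resulting theory.
\begin{theorem}\label{thm:main3}
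    \begin{enumerate}[(1)]
        \item If $n\geq3$, the weight of a nonzero form for a subgroup of finite index in $\SL_n(A)$, with any projective factor and any multiplier system, lies in $\frac{1}{q_0-1}\Z$.
        \item If $A=\F_q[T]$, the ring of modular forms for $\SL_n(A)$ and all projective factors, with the multipliers of \S\ref{sec:global}, is the polynomial ring $C[g_1,\dots,g_{n-1},\eta]$.
              Here $g_i$ is the usual coefficient form of weight $q^i-1$, and $\eta=\theta_{A^n}$ has weight $1/(q-1)$.
    \end{enumerate}
\end{theorem}
We do not prove analogues of the Shimura correspondence or of the Serre--Stark theorem \cite{ss} on the span of the theta series.

\subsection*{Organization}
Three lemmas on measures are proved in \S\ref{sec:measures}.
In \S\ref{sec:prelim} we state the known results that we need on metaplectic groups, invertible functions and Drinfeld modular forms.
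Theorem \ref{thm:main1} is proved in \S\ref{sec:factors}, Theorem \ref{thm:main2} in \S\ref{sec:theta}, and Theorem \ref{thm:main3} in \S\ref{sec:global}.

\subsection*{Convention \& Notation}
Let $\cO$ be the ring of integers of $F$, $\varpi$ a prime element, and $p$ the residual characteristic.
We normalize $|\varpi|=q^{-1}$, and put
\begin{equation*}
    N=q^n-1,\qquad Q=\frac{q^n-1}{q-1}.
\end{equation*}
Elements of $V=F^n$ are row vectors, with standard basis $e_1,\dots,e_n$, and $P$ is the projective space of $V$.
The group $\GL_n(F)$ acts on both from the right.
Let $\wO$ be the set of columns $z\in C^n$ such that $vz\neq0$ for all nonzero $v\in V$.
Functions on $\Omega$ are regarded as homogeneous functions of degree $0$ on $\wO$.

For $m\geq1$, let $\cP_m$ be the partition of $P$ into the fibres of reduction modulo $\varpi^m$, and put $\cP_0=\{P\}$.
A \emph{measure} is a finitely additive function on the compact open subsets of $P$.
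We put $(\mu g)(S)=\mu(Sg^{-1})$.
We embed $F^{n-1}$ in $P$ by $x\mapsto[1:x]$, and write $D$ for the image of $\cO^{n-1}$.
Finally, put
\begin{equation*}
    t=\diag(\varpi,\varpi^{-1},1,\dots,1),\qquad \sigma_\zeta=\diag(\zeta,1,\dots,1),\qquad \Sigma=\{\sigma_\zeta\mid\zeta\in\mu_{q-1}\}.
\end{equation*}

\section{Measures on the projective space}\label{sec:measures}
In this section we determine the invariant measures on $P$, and the cocycles with values in measures.
\begin{lemma}\label{lem:invariant}
    Let $X$ be an abelian group.
    The map $\mu\mapsto\mu(D)$ is an isomorphism from the group of $G$-invariant $X$-valued measures onto $\{a\in X\mid Na=0\}$.
    For such a measure, we have $\mu(P)=Q\mu(D)$.
\end{lemma}
\begin{proof}
    Let $\mu$ be invariant.
    The stabilizer of $F^{n-1}$ in $G$ contains the translations and $\SL_{n-1}(F)$.
    Hence the measure of a coset of an $\cO$-lattice of volume $q^{-i}$ in $F^{n-1}$ depends only on $i$.
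    Call it $a_i$.
    Subdividing a lattice gives $a_i=qa_{i+1}$.
    Since $t^{-1}$ acts by
    \begin{equation}\label{eq:t}
        (x_2,x_3,\dots,x_n)\mapsto(\varpi^2x_2,\varpi x_3,\dots,\varpi x_n),
    \end{equation}
    we also have $a_{i+n}=a_i$.
    Thus $a_0=\mu(D)$ is killed by $N$ and determines all $a_i$.
    The members of $\cP_m$, for $m\geq1$, are $G$-translates of $\varpi^m\cO^{n-1}$, so $a_0$ determines $\mu$.
    Taking $m=1$, we get $\mu(P)=Qa_{n-1}=Qqa_0=Qa_0$.

    It remains to construct an invariant measure with values in $\Z/N=\Z[1/q]/N$ whose value on $D$ is a unit.
    Take the Haar measure on $V$ with $\vol(\cO^n)=1$.
    Given $S\subset P$, choose a compact open set $S^*\subset V\setminus\{0\}$ which meets each line of $S$ in exactly one $\cO^\times$-orbit, and meets no other line.
    Since $\mu_{q-1}$ acts freely on $S^*$, we have $\vol(S^*)\in(q-1)\Z[1/q]$.
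    Any other choice has the form $\bigsqcup_i\varpi^iS_i^*$, for a finite partition of $S^*$ into $\cO^\times$-stable compact open sets $S_i^*$.
    Its volume differs from that of $S^*$ by $\sum_i(q^{-ni}-1)\vol(S_i^*)\in N(q-1)\Z[1/q]$.
    Therefore $S\mapsto\vol(S^*)/(q-1)$ is well defined modulo $N$.
    It is additive and $G$-invariant, and its value on $D$ is $1/q$.
\end{proof}

Suppose for the moment that $q>2$.
The fixed points of $\Sigma$ in $P$ are $[e_1]$ and the points $[v]$ with $v_1=0$.
The same description holds modulo $\varpi^m$ for each $\sigma_\zeta\neq1$, because $\zeta-1$ is a unit.
Thus, for every $q$:
\begin{equation}\label{eq:dichotomy}
    \text{a member of $\cP_m$ has trivial stabilizer in $\Sigma$, or contains a fixed point of $\Sigma$.}
\end{equation}
\begin{lemma}\label{lem:lift}
    Let $\bar\nu$ be a $G$-invariant measure with values in $\frac1N\Z/\Z$, and let $r\in\frac1N\Z$ lift $\bar\nu(P)$.
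    Then $\bar\nu$ lifts to a $\Sigma$-invariant $\frac1N\Z$-valued measure $\nu$ with $\nu(P)=r$.
\end{lemma}
\begin{proof}
    All members of $\cP_m$ have the same $\bar\nu$-measure.
    Suppose that $\nu$ has been defined on $\cP_m$.
    Take one member $S$ from each $\Sigma$-orbit in $\cP_m$.
    By \eqref{eq:dichotomy}, some member $S'\subset S$ of $\cP_{m+1}$ is preserved by the stabilizer of $S$.
    Give all the other members of $\cP_{m+1}$ in $S$ one common value which lifts their $\bar\nu$-measure, and define $\nu(S')$ by additivity.
    Then extend to $\cP_{m+1}$ by $\Sigma$-invariance.
\end{proof}

\begin{lemma}\label{lem:coboundary}
    Let $(\mu_g)_{g\in G}$ be $\Q$-valued measures such that $\mu_{gg'}=\mu_gg'+\mu_{g'}$.
    Assume that, for each $S$, we have $\mu_g(S)=0$ for all $g$ near $1$.
    Then there is a unique $\Q$-valued measure $\nu$ such that $\mu_g=\nu g-\nu$ for all $g$.
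\end{lemma}
\begin{proof}
    Uniqueness follows from Lemma \ref{lem:invariant}.
    Let $I$ be the space of locally constant functions $P\to\Q$, with $(g\varphi)(v)=\varphi(vg)$.
    The formula $g(x,\varphi)=(x+\mu_g(\varphi),g\varphi)$ defines an admissible smooth representation on $\Q\oplus I$, which is an extension of $I$ by the trivial representation.
    The smooth dual $I^\vee$ is the unnormalized induction of the modulus character $\delta$ of a maximal parabolic subgroup, with Levi subgroup $L$.
    Induction and the Jacquet functor are exact, so Frobenius reciprocity gives
    \begin{equation*}
        \Ext^1_G(1,I^\vee)=\Ext^1_L(1,\delta).
    \end{equation*}
    This group is zero, since $\delta$ is nontrivial on the centre of $L$.
    Hence the dual extension splits, and so does the original one.
    A splitting $\varphi\mapsto(\nu(\varphi),\varphi)$ gives the required measure.
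\end{proof}

\section{The metaplectic group and the Drinfeld space}\label{sec:prelim}
In this section we collect known results.
\subsection{The metaplectic group}\label{subsec:metap}
The following is the part prime to $p$ of the theorem of Moore \cite{moo} and Matsumoto \cite{mat}.
\begin{proposition}\label{prop:moore}
    There is a topological central extension $1\to\mu_{q-1}\to\wG\to G\to1$ with the following properties.
    \begin{enumerate}[(1)]
        \item Every topological central extension of $G$ by a finite cyclic group $Z$ of order prime to $p$ is the push-out of $\wG$ along a unique homomorphism $\epsilon\colon\mu_{q-1}\to Z$.
        \item The automorphism $g\mapsto\sigma_\zeta g\sigma_\zeta^{-1}$ lifts to an automorphism of $\wG$ which is trivial on $\mu_{q-1}$ and multiplies each element over $t$ by $\zeta$.
    \end{enumerate}
\end{proposition}
Assertion (2) is the commutator formula for diagonal matrices \cite[\S0.1]{kp}, combined with the value of the tame symbol at $(\zeta,\varpi)$.
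It fixes our identification of the kernel with $\mu_{q-1}$.
Since $G$ is perfect, a lift which is trivial on the kernel is unique, for any central extension.
Hence $\epsilon(\zeta)$ can be read off from the action of such a lift on the elements over $t$.

Note also that $\wG$ is perfect.
Indeed, its abelianization is a quotient of $\mu_{q-1}$, so the automorphisms in (2) act trivially on it.
Applying them to an element over $t$ shows that every $\zeta$ has trivial image.

\subsection{Invertible functions}
A \emph{homogeneous unit} is a nowhere vanishing holomorphic function on $\wO$ which is homogeneous of some integral degree.
The following is due to van der Put for $n=2$ (see \cite{fvdp}), and to Gekeler \cite{gek20} in general; see also Junger \cite{jun}.
The statement for degree zero gives the general one on multiplying by powers of $z_n$.
\begin{proposition}\label{prop:units}
    There is an isomorphism $u\mapsto[u]$ from the group of homogeneous units modulo $C^\times$ onto the group of $\Z$-valued measures, characterized by
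    \begin{equation}\label{eq:product}
        \frac{u(z)}{u(z')}=\lim_{m\to\infty}\prod_{S\in\cP_m}\left(\frac{v_Sz}{v_Sz'}\right)^{[u](S)}
    \end{equation}
    for any choice of points $[v_S]\in S$.
    The degree of $u$ is $[u](P)$, and $[u\circ g]=[u]g$ for $g\in\GL_n(F)$.
\end{proposition}
Let $m\geq1$, and let $S\in\cP_m$ contain the line of a primitive vector $v_0\in\cO^n$.
Choose $z_S,z_S'\in\wO$ such that $v\mapsto|vz_S|$ and $v\mapsto|vz'_S|$ are the norms attached to the lattices $\cO v_0+\varpi^{m-1}\cO^n$ and $\cO v_0+\varpi^m\cO^n$.
Then $|vz_S/vz_S'|$ is $1$ on $S$ and $q^{-1}$ outside $S$.
Hence, for $u$ of degree $0$,
\begin{equation}\label{eq:slope}
    [u](S)=\log_q|u(z_S)/u(z_S')|.
\end{equation}

\subsection{Drinfeld modular forms of integral weight}
Suppose that $F=K_\infty$, as in the introduction.
A \emph{congruence subgroup} of $\SL_n(K)$ is a subgroup which contains a principal congruence subgroup of $\SL_n(A)$ with finite index.
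A \emph{weak modular form} of weight $w\in\Z$ for such a group $\Gamma$ is a $\Gamma$-invariant holomorphic function $f$ on $\wO$, homogeneous of degree $-w$.
We say that $z$ tends to infinity \emph{on a vertical line} if $z_2,\dots,z_n$ are fixed and the distance from $z_1$ to $Fz_2+\dots+Fz_n$ tends to infinity.
\begin{proposition}[\cite{bbp}]\label{prop:bbp}
    \begin{enumerate}[(1)]
        \item A weak modular form $f$ is a modular form (resp.\ a cusp form) if and only if, for every $\gamma\in\GL_n(K)$, the function $f(\gamma z)$ is bounded (resp.\ tends to $0$) as $z$ tends to infinity on any vertical line.
        \item The modular forms of given weight for $\Gamma$ make up a finite-dimensional space.
        \item If $A=\F_q[T]$, the ring of modular forms for $\SL_n(A)$ is the polynomial ring $C[g_1,\dots,g_{n-1},h]$.
              Here $g_1,\dots,g_{n-1},\Delta$ are the coefficients of the Drinfeld module attached to $A^nz$.
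              The form $h$ has weight $Q$, satisfies $h^{q-1}\in C^\times\Delta$, and transforms under $\GL_n(A)$ by $\det^{-1}$.
    \end{enumerate}
\end{proposition}

\section{Factors of automorphy}\label{sec:factors}
In this section $F$ is an arbitrary non-archimedean local field.
\subsection{Classification}
\begin{theorem}\label{thm:weights}
    For each projective factor $J$, there is a unique $\frac1N\Z$-valued measure $\nu_J$ such that
    \begin{equation*}
        [J(g,\cdot)]=\nu_Jg-\nu_J\qquad(g\in G).
    \end{equation*}
    Every $\Q$-valued measure which is $G$-invariant modulo $\Z$ arises in this way.
    The map $J\mapsto(\nu_J(D),\nu_J(P))$ is an isomorphism from the group of equivalence classes of projective factors onto
    \begin{equation*}
        \left\{(a,r)\in\tfrac1N\Z/\Z\times\Q\ \middle|\ r\equiv Qa\bmod\Z\right\},
    \end{equation*}
    and $\nu_J(P)$ is the unique weight of $J$.
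\end{theorem}
\begin{proof}
    The measures $\mu_g=[J(g,\cdot)]$ satisfy $\mu_{gg'}=\mu_gg'+\mu_{g'}$.
    By \eqref{eq:slope}, the integer $\mu_g(S)$ depends continuously on $g$, so it vanishes near $1$.
    Lemma \ref{lem:coboundary} gives a unique $\Q$-valued $\nu_J$.
    It is invariant modulo $\Z$, so $N\nu_J$ is $\Z$-valued by Lemma \ref{lem:invariant}.

    Conversely, let $\nu$ be invariant modulo $\Z$.
    Fix $z_0\in\wO$, and let $J(g,\cdot)$ be the unit with measure $\nu g-\nu$ and value $1$ at $z_0$.
    It is a cocycle modulo constants.
    By the ultrametric inequality, the convergence in \eqref{eq:product} is uniform in the measure and locally uniform in $z$.
    For fixed $m$, the exponents $(\nu g-\nu)(S)$, $S\in\cP_m$, are locally constant in $g$.
    Thus $J$ is jointly continuous, and it is a projective factor.

    By Proposition \ref{prop:units}, two factors $J$ and $J'$ are equivalent if and only if $\nu_J-\nu_{J'}$ is $\Z$-valued of total mass $0$.
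    The description of the group of classes now follows from Lemmas \ref{lem:invariant} and \ref{lem:lift}.
    Finally, $\nu_j$ is the Dirac measure at $[e_n]$, so $j$ corresponds to $(0,1)$.
    If $J$ corresponds to $(a,r)$, then $J^N$ is equivalent to $j^{Nr}$, and no weight other than $r$ is possible.
\end{proof}
Multiplication by $Q$ maps $\frac1N\Z/\Z$ onto $\frac1{q-1}\Z/\Z$, with kernel of order $Q$.
This proves Theorem \ref{thm:main1} (1).

\subsection{The central extension}
\begin{theorem}\label{thm:cover}
    Let $J$ be a projective factor of weight $r=k/(q-1)$, and $\Phi_J$ a homogeneous unit with $[\Phi_J]=N\nu_J$.
    There is a unique cocycle $\wJ\colon\wG\to\cO(\Omega)^\times$ such that $\wJ(\tilde g,\cdot)\in C^\times J(g,\cdot)$ whenever $\tilde g$ lies over $g$.
    It satisfies
    \begin{equation}\label{eq:cover}
        \wJ(\zeta,z)=\zeta^k\quad(\zeta\in\mu_{q-1}),\qquad \wJ(\tilde g,z)^N=\Phi_J(gz)/\Phi_J(z).
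    \end{equation}
\end{theorem}
\begin{proof}
    Uniqueness holds because $\wG$ is perfect.
    The assertion is unchanged if we replace $J$ by an equivalent factor.
    By Lemma \ref{lem:lift}, we may therefore assume that $\nu=\nu_J$ is $\Sigma$-invariant, and that $J$ is the jointly continuous factor constructed in the last proof.
    Write $\Phi=\Phi_J$, and put
    \begin{equation*}
        G_J=\left\{(g,\varphi)\in G\times\cO(\Omega)^\times\ \middle|\ \varphi(z)^N=\Phi(gz)/\Phi(z)\right\},\qquad (g,\varphi)(g',\varphi')=(gg',(\varphi\circ g')\varphi').
    \end{equation*}
    The functions $\varphi$ which occur over $g$ are the $bJ(g,\cdot)$ with $b^N=\Phi(gz_0)/\Phi(z_0)$.
    Topologize $G_J$ by $(g,\varphi)\mapsto(g,\varphi(z_0))$.
    By Hensel's lemma and the continuity of $J$, it is a topological central extension of $G$ by $\mu_N(C)$.
    Since $p\nmid N$, it is the push-out of $\wG$ along some $\epsilon$.
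    This gives $\wJ$, and it remains to show that $\epsilon(\zeta)=\zeta^k$.
    We may assume that $q>2$.

    Since $\Phi\circ\sigma_\zeta$ is a constant multiple of $\Phi$, the map
    \begin{equation}\label{eq:auto}
        (g,\varphi)\mapsto(\sigma_\zeta^{-1}g\sigma_\zeta,\varphi\circ\sigma_\zeta)
    \end{equation}
    is an automorphism of $G_J$, trivial on $\mu_N(C)$.
    Let $(t,\varphi)\in G_J$.
    The measure $\lambda=[\varphi]=\nu t-\nu$ is $\Sigma$-invariant.
    We calculate $\varphi(\sigma_\zeta z)/\varphi(z)$ by \eqref{eq:product}, choosing the points $[v_S]$ equivariantly for $\Sigma$.
    This is possible by \eqref{eq:dichotomy}.
    The product over a free orbit is $1$.
    A fixed point $[v]$ with $v_1=0$ gives the ratio $1$, and $[e_1]$ gives the ratio $\zeta$.
    Since $[e_1]$ is the only fixed point in $D$, the $\lambda$-measure of the member of $\cP_m$ containing it is congruent to $\lambda(D)$ modulo $q-1$.
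    Hence
    \begin{equation*}
        \varphi\circ\sigma_\zeta=\zeta^{\lambda(D)}\varphi.
    \end{equation*}

    By \eqref{eq:t}, the set $Dt^{-1}$ is a sublattice of index $q^n$ in $D$, and $\lambda(D)=-\nu(D\setminus Dt^{-1})$.
    The $q^n-1$ nonzero cosets of $Dt^{-1}$ in $D$ form $Q$ free $\Sigma$-orbits.
    Let $D'$ be the union of one coset from each orbit.
    Each coset is a $G$-translate of $D$, so
    \begin{equation*}
        \nu(D')\equiv Q\nu(D)\equiv r\pmod\Z
    \end{equation*}
    by Lemma \ref{lem:invariant}.
    Since $\nu$ is $\Sigma$-invariant, we obtain
    \begin{equation*}
        \lambda(D)=-(q-1)\nu(D')\equiv-k\pmod{q-1}.
    \end{equation*}
    Thus the inverse of \eqref{eq:auto} multiplies the elements over $t$ by $\zeta^k$.
    Proposition \ref{prop:moore} (2) now gives $\epsilon(\zeta)=\zeta^k$.
\end{proof}
This completes the proof of Theorem \ref{thm:main1}.
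For $f\in\cO(\Omega)$, we put
\begin{equation*}
    (f|\tilde g)(z)=\wJ(\tilde g,z)^{-1}f(gz),\qquad f^\flat=f^N/\Phi_J,
\end{equation*}
where $J$ is understood from the context.
The function $f^\flat$ is homogeneous of degree $-Nr\in\Z$, and \eqref{eq:cover} gives
\begin{equation}\label{eq:flat}
    (f|\tilde g)^\flat=f^\flat\circ g.
\end{equation}

\section{Theta series}\label{sec:theta}
From now on, let $K$, $\F$, $q_0$, $A$ and $F=K_\infty$ be as in the introduction.
We normalize the Haar measure on $V$ so that $A^n$ has covolume $1$.
The letter $B$ denotes an $\cO$-lattice in $V$, and limits over $B$ are taken as $B$ exhausts $V$.

\subsection{Construction}
Recall the Moore determinant \cite[\S1.3]{gossbook}:
\begin{equation}\label{eq:moore}
    M(x_1,\dots,x_d)=\det\bigl(x_i^{q_0^{l-1}}\bigr)_{1\leq i,l\leq d}
    =\prod_{i=1}^d\ \prod_{c\in\F^{i-1}}(x_i+c_1x_1+\dots+c_{i-1}x_{i-1}).
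\end{equation}
It is alternating and $\F$-multilinear.
For a finite $\F$-subspace $W\subset V$ with basis $w_1,\dots,w_d$, put $M_W(z)=M(w_1z,\dots,w_dz)$.
This is well defined up to $\F^\times$, and it is a product of one linear form for each $\F$-line in $W$.

Let $\Lambda$ be an $\F$-lattice of covolume $1$.
If $\Lambda+B_0=V$, then every coset of $B_0$ contains exactly $\vol(B_0)$ points of $\Lambda$.
For $S\subset P$ compact open, let $V_S$ be the set of nonzero vectors over $S$.
Outside a bounded set, $V_S$ is a union of cosets of $B_0$.
Hence
\begin{equation}\label{eq:nu}
    \nu_\Lambda(S)=\frac{\vol(B\cap V_S)-\#(\Lambda\cap B\cap V_S)}{q_0-1}
\end{equation}
does not depend on $B$, for $B$ large.
It is a $\Q$-valued measure, and
\begin{equation}\label{eq:mass}
    \nu_\Lambda(P)=\frac1{q_0-1},\qquad \nu_{\Lambda g}=\nu_\Lambda g\quad(g\in G).
\end{equation}
The first equality holds because $\Lambda\cap B$ has $\vol(B)-1$ nonzero elements.

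\begin{lemma}\label{lem:ratio}
    Let $\Lambda$ and $\Lambda'$ be $\F$-lattices of covolume $1$.
    The limit
    \begin{equation*}
        R(\Lambda,\Lambda')=\lim_BM_{\Lambda\cap B}/M_{\Lambda'\cap B}
    \end{equation*}
    exists in $\cO(\Omega)^\times/\F^\times$, and $[R(\Lambda,\Lambda')]=\nu_{\Lambda'}-\nu_\Lambda$.
    Moreover,
    \begin{equation*}
        R(\Lambda,\Lambda')R(\Lambda',\Lambda'')=R(\Lambda,\Lambda''),\qquad R(\Lambda g,\Lambda'g)=R(\Lambda,\Lambda')\circ g\quad(g\in G).
    \end{equation*}
\end{lemma}
\begin{proof}
    Choose $B_0$ such that $\Lambda+B_0=\Lambda'+B_0=V$.
    Both lattices map onto $V/B_0$, with kernels of the same order.
    So there is an $\F$-linear bijection $\lambda\mapsto\lambda'$ from $\Lambda$ to $\Lambda'$ with $\lambda'-\lambda\in B_0$.
    For $B\supset B_0$, the quotient of the Moore determinants is, up to $\F^\times$, the product of $\lambda z/\lambda'z$ over the $\F$-lines $\F\lambda\subset\Lambda\cap B$.
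    On an affinoid subset of $\Omega$, with $z_n=1$, the quantity $|vz|$ is uniformly comparable to $\max_i|v_i|$.
    Hence the factors tend to $1$ uniformly, and the product converges to a unit.
    By \eqref{eq:slope}, its measure on a given $S$ equals that of the partial product for large $B$, which is $\nu_{\Lambda'}(S)-\nu_\Lambda(S)$.
    The last two identities are clear from the definition.
\end{proof}

Fix an $\F$-lattice $\Lambda_0$ of covolume $1$, and let $\theta_\Lambda$ be a representative of $R(\Lambda,\Lambda_0)$.
Another choice of $\Lambda_0$ multiplies all the $\theta_\Lambda$ by a common unit, which amounts to a change of trivialization of the line bundle.
By Lemma \ref{lem:ratio} and \eqref{eq:mass}, the measure $\nu_{\Lambda_0}$ is $G$-invariant modulo $\Z$.
Let $J_\theta$ be a projective factor with this measure (Theorem \ref{thm:weights}), and put $\Phi=\Phi_{J_\theta}$.
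\begin{proposition}\label{prop:theta}
    The factor $J_\theta$ has weight $1/(q_0-1)$, and the following hold for every $\F$-lattice $\Lambda$ of covolume $1$.
    \begin{enumerate}[(1)]
        \item $\theta_\Lambda|\tilde g\in\F^\times\theta_{\Lambda g}$ for all $\tilde g\in\wG$.
        \item For each $\gamma\in\GL_n(F)$, the function $\theta_\Lambda^\flat(\gamma z)$ tends to $0$ as $z$ tends to infinity on a vertical line.
    \end{enumerate}
\end{proposition}
\begin{proof}
    The weight is given by \eqref{eq:mass}.
    Both $\wJ_\theta(\tilde g,\cdot)$ and $R(\Lambda_0,\Lambda_0g)$ are cocycles with values in $\cO(\Omega)^\times/\F^\times$, and they have the same measure.
    Their quotient is a homomorphism $\wG\to C^\times/\F^\times$, which is trivial since $\wG$ is perfect.
    Hence, modulo $\F^\times$,
    \begin{equation*}
        \theta_\Lambda|\tilde g=R(\Lambda g,\Lambda_0g)R(\Lambda_0,\Lambda_0g)^{-1}=\theta_{\Lambda g}.
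    \end{equation*}

    For (2), put
    \begin{equation*}
        E(\Lambda,z)=\sum_{0\neq\lambda\in\Lambda\cap B}\log|\lambda z|-\int_B\log|vz|\,dv.
    \end{equation*}
    As with \eqref{eq:nu}, this does not depend on $B$ for $B$ large.
    By definition, $(q_0-1)\log|\theta_\Lambda(z)|=E(\Lambda,z)-E(\Lambda_0,z)$.
    The function $\log|vz/vz'|$ is locally constant on $P$, so \eqref{eq:product} and \eqref{eq:nu} give
    \begin{equation*}
        \frac1N\log\left|\frac{\Phi(z)}{\Phi(z')}\right|=\int_P\log\left|\frac{vz}{vz'}\right|d\nu_{\Lambda_0}=-\frac{E(\Lambda_0,z)-E(\Lambda_0,z')}{q_0-1}.
    \end{equation*}
    Therefore $\log|\theta_\Lambda^\flat(z)|-\frac{N}{q_0-1}E(\Lambda,z)$ is constant.

    Put $B_\rho=\{v\in V\mid|vz|\leq\rho\}$, $\alpha(\rho)=\vol(B_\rho)$, and $\beta(\rho)=\#(\Lambda\cap B_\rho)$.
    For large $\rho_1$ we have $\alpha(\rho_1)=\beta(\rho_1)$, and integration by parts gives
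    \begin{equation*}
        E(\Lambda,z)=-\log\rho_1+\int_0^{\rho_1}\bigl(1+\alpha(\rho)-\beta(\rho)\bigr)\frac{d\rho}{\rho}.
    \end{equation*}
    Since $B_\rho/(\Lambda\cap B_\rho)$ embeds in $V/\Lambda$, we have $\beta\geq\max(1,\alpha)$.
    Thus $1+\alpha-\beta\leq\min(1,\alpha)$.
    Put $\rho_0(z)=\inf\{\rho\mid\alpha(\rho)\geq1\}$.
    Using $\alpha(\rho/q)=q^{-n}\alpha(\rho)$ on the interval $(0,\rho_0(z))$, we obtain
    \begin{equation*}
        E(\Lambda,z)\leq-\log\rho_0(z)+2\log q.
    \end{equation*}

    Now let $z$ tend to infinity on a vertical line, and fix $\rho$.
    If $y$ is the distance from $z_1$ to $Fz_2+\dots+Fz_n$, then $v\in B_\rho$ implies $|v_1|\leq\rho/y$.
    For given $v_1$, the other coordinates of $v$ lie in one coset of a fixed $\cO$-lattice.
    Hence $\alpha(\rho)\to0$.
    Replacing $z$ by $\gamma z$ multiplies $\alpha(\rho)$ by a constant.
    Thus $\rho_0(\gamma z)\to\infty$, and (2) follows.
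\end{proof}

\subsection{Linear relations}
\begin{theorem}\label{thm:plucker}
    Let $\Lambda_-\subset\Lambda_+$ be $\F$-lattices, where $\Lambda_-$ has covolume $q_0^d$ with $0\leq d\leq\dim_\F\Lambda_+/\Lambda_-$.
    There is an $\F$-linear map
    \begin{equation*}
        \Theta\colon{\textstyle\bigwedge^d_\F}(\Lambda_+/\Lambda_-)\to\cO(\Omega)
    \end{equation*}
    such that $\Theta(x_1\wedge\dots\wedge x_d)\in\F^\times\theta_\Lambda$ whenever $\Lambda=\Lambda_-\oplus\F x_1\oplus\dots\oplus\F x_d\subset\Lambda_+$.
    If $g\in G$ preserves $\Lambda_-$ and $\Lambda_+$, then there is $\chi(\tilde g)\in\F^\times$ such that
    \begin{equation*}
        \Theta(x)|\tilde g=\chi(\tilde g)\Theta(xg)\qquad\text{for all $x$.}
    \end{equation*}
\end{theorem}
\begin{proof}
    For a discrete $\F$-subspace $W\subset V$, put $e_{W,z}(X)=X\prod_{0\neq w\in W}(1-X/wz)$.
    This function is $\F$-linear in $X$, with kernel $Wz$.
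    Hence
    \begin{equation*}
        m(x_1\wedge\dots\wedge x_d;z)=M\bigl(e_{\Lambda_-,z}(x_1z),\dots,e_{\Lambda_-,z}(x_dz)\bigr)
    \end{equation*}
    extends linearly to $\bigwedge^d_\F(\Lambda_+/\Lambda_-)$, and it does not vanish on nonzero decomposable vectors.

    Let $\Lambda$ be as in the statement, let $B$ contain the $x_i$, and put $W=\Lambda_-\cap B$.
    Then $\Lambda\cap B=W\oplus\F x_1\oplus\dots\oplus\F x_d$.
    Grouping the factors of \eqref{eq:moore} by cosets of $W$, we get
    \begin{equation*}
        M_{\Lambda\cap B}(z)=c_W(z)\,M\bigl(e_{W,z}(x_1z),\dots,e_{W,z}(x_dz)\bigr),
    \end{equation*}
    where $c_W(z)\neq0$ does not depend on the $x_i$.
    Fix one such lattice $\Lambda'$, with decomposable vector $x'$.
    Passing to the limit, we find $\theta_\Lambda/\theta_{\Lambda'}=m(x_1\wedge\dots\wedge x_d;\cdot)/m(x';\cdot)$ modulo $\F^\times$.
    We may therefore take $\Theta(x)=u\cdot m(x;\cdot)$, where $u=\theta_{\Lambda'}/m(x';\cdot)$.

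    If $g$ preserves $\Lambda_\pm$, then $m(x;gz)=m(xg;z)$.
    This gives the last formula with $\chi(\tilde g)=(u|\tilde g)/u$, which does not depend on $x$.
    Taking $x=x'$ and using Proposition \ref{prop:theta} (1), we see that $\chi(\tilde g)\in\F^\times$.
\end{proof}
As in the classical case, the translates of a theta series span a much smaller space than their number suggests.
\begin{corollary}
    Let $\mathfrak{p}$ be a prime of $A$ of degree $e$ over $\F$, let $0<i<n$, and let $\Lambda_-\subset K^n$ be an $A$-lattice of covolume $q_0^{ie}$.
    As $\Lambda$ runs over the $A$-lattices containing $\Lambda_-$ with $\Lambda/\Lambda_-\cong(A/\mathfrak{p})^i$, the $\theta_\Lambda$ span a $C$-vector space of dimension $\binom ni^e$.
\end{corollary}
\begin{proof}
    Put $\Lambda_+=\mathfrak{p}^{-1}\Lambda_-$.
    Then $(\Lambda_+/\Lambda_-)\otimes_\F C$ is a sum of $n$-dimensional spaces $W_\iota$, indexed by the $\F$-embeddings $\iota\colon A/\mathfrak{p}\to C$.
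    The Pl\"ucker vectors of the $\Lambda/\Lambda_-$ lie in $\bigotimes_\iota\bigwedge^iW_\iota$.
    The stabilizer of $\Lambda_-$ in $\SL_n(K)$ maps onto $\SL_n(A/\mathfrak{p})$, by strong approximation.
    By Steinberg's theorem \cite{ste} on tensor products of distinct Frobenius twists of restricted irreducible representations, this group acts irreducibly on $\bigotimes_\iota\bigwedge^iW_\iota$.
    Hence the Pl\"ucker vectors span this space.
    The kernel of the $C$-linear extension of $\Theta$ on it is a proper subrepresentation, so it is zero.
\end{proof}

\subsection{Modular forms and Hecke operators}\label{subsec:forms}
By \eqref{eq:cover}, the restriction of $\wJ_\theta$ to $\mu_{q-1}$ is the norm map $\zeta\mapsto\zeta^{(q-1)/(q_0-1)}$ onto $\F^\times$.
Let $G^\sharp$ be the quotient of $\wG$ by its kernel.
This is the metaplectic cover of degree $q_0-1$, and $\wJ$ factors through it whenever the weight of $J$ lies in $\frac1{q_0-1}\Z$.

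Let $J$ be such a factor, $\Gamma$ a congruence subgroup, and $s\colon\Gamma\to G^\sharp$ a splitting.
If $f\in\cO(\Omega)$ is fixed by $s(\Gamma)$, then $f^\flat$ is a weak modular form by \eqref{eq:flat}.
We call $f$ a \emph{modular form} (resp.\ a \emph{cusp form}) if $f^\flat$ is one.
By Proposition \ref{prop:bbp} (1) and the inequality $|(f+f')^\flat|\leq\max(|f^\flat|,|f'^\flat|)$, these conditions define vector spaces.

If $\Lambda$ is arithmetic of covolume $1$, its stabilizer $\Gamma_\Lambda$ in $\SL_n(K)$ is a congruence subgroup.
By Proposition \ref{prop:theta} (1), each element of $\Gamma_\Lambda$ has a unique lift to $G^\sharp$ which fixes $\theta_\Lambda$.
These lifts form a splitting $s_\Lambda$.
Let $\cM_k(\Gamma,s_\Lambda)$ be the space of modular forms for $J_\theta^k$, a congruence subgroup $\Gamma\subset\Gamma_\Lambda$, and this splitting.
Let $\cM_k$ be the union of all these spaces.
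\begin{theorem}\label{thm:forms}
    \begin{enumerate}[(1)]
        \item For arithmetic $\Lambda$ and $k\geq1$, the function $\theta_\Lambda^k$ is a nonzero cusp form of weight $k/(q_0-1)$.
        \item Any two splittings $s_\Lambda$ and $s_{\Lambda'}$ agree on a congruence subgroup.
              The set $\cM_k$ is a vector space, stable under the preimage of $\SL_n(K)$.
        \item The space $\cM_k(\Gamma,s_\Lambda)$ is finite-dimensional.
              For every $\tilde\gamma\in G^\sharp$ over $\SL_n(K)$, it is preserved by the Hecke operator
              \begin{equation*}
                  f\mapsto\sum_{x\in s_\Lambda(\Gamma)\backslash s_\Lambda(\Gamma)\tilde\gamma s_\Lambda(\Gamma)}f|x,
              \end{equation*}
              in which the sum is finite.
    \end{enumerate}
\end{theorem}
\begin{proof}
    Assertion (1) follows from Propositions \ref{prop:theta} (2) and \ref{prop:bbp} (1).

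    Choose $a\in A$ such that $\Lambda$ and $\Lambda'$ lie between $\Lambda_-=aA^n$ and $\Lambda_+=a^{-1}A^n$.
    An element $g$ of the principal congruence subgroup of level $a^2$ acts trivially on $\Lambda_+/\Lambda_-$.
    By Theorem \ref{thm:plucker}, a lift $\tilde g$ multiplies $\theta_\Lambda$ and $\theta_{\Lambda'}$ by the same scalar.
    Hence $s_\Lambda(g)=s_{\Lambda'}(g)$, and $\cM_k$ is a vector space.
    For $\gamma\in\SL_n(K)$, the lattice $\Lambda\gamma$ is arithmetic, and $\tilde\gamma^{-1}s_\Lambda(g)\tilde\gamma=s_{\Lambda\gamma}(\gamma^{-1}g\gamma)$ by Proposition \ref{prop:theta} (1).
    Together with \eqref{eq:flat}, this proves (2).

    It also shows that $s_\Lambda(\Gamma)$ is commensurable with its conjugate by $\tilde\gamma$.
    So the sum in (3) is finite.
    It lies in $\cM_k$ and is fixed by $s_\Lambda(\Gamma)$.
    Finally, choose $m$ with $mN\geq k$.
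    For $f\in\cM_k(\Gamma,s_\Lambda)$, the function $f\theta_\Lambda^{mN-k}\Phi^{-m}$ is a weak modular form for $\Gamma$ of weight $mN/(q_0-1)$.
    Its $N$-th power is a constant multiple of $f^\flat(\theta_\Lambda^\flat)^{mN-k}$, so it is a modular form.
    This linear map is injective, and Proposition \ref{prop:bbp} (2) gives the finite-dimensionality.
\end{proof}
This completes the proof of Theorem \ref{thm:main2}.
When $q_0$ is odd, $\theta_\Lambda^{(q_0-1)/2}$ is a cusp form of weight $\frac12$.

\section{The weights and the ring of modular forms}\label{sec:global}
If $\infty$ has degree greater than one, then Theorem \ref{thm:main1} allows more weights than the theta series provide.
We first show that these do not occur globally in higher rank.
The argument is the one used by Deligne \cite{del} for symplectic groups.
\begin{theorem}\label{thm:sharp}
    Let $n\geq3$, and let $J$ be a projective factor of weight $r$.
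    Suppose that a nonzero $f\in\cO(\Omega)$ satisfies $f|\tilde\gamma\in C^\times f$ for all $\tilde\gamma$ over a subgroup $\Gamma$ of finite index in $\SL_n(A)$.
    Then $(q_0-1)r\in\Z$.
\end{theorem}
\begin{proof}
    Write $r=k/(q-1)$.
    Let $G'$ be the push-out of $\wG$ along $\zeta\mapsto\zeta^k$, an extension of $G$ by the image $Z$ of this map.
    The preimage of $\Gamma$ in $G'$ acts on $f$ by a character which is faithful on $Z$.
    Since $\Gamma$ has property (T) \cite{kaz}, its abelianization is finite, so this character has finite order.
    Its kernel $\Gamma'$ maps isomorphically onto a subgroup of finite index in $\SL_n(A)$.

    The preimage of $\SL_n(K)$ in $G'$ commensurates $\Gamma'$.
    Complete it with respect to the subgroups of finite index in $\Gamma'$.
    By Bass--Milnor--Serre \cite{bms}, every subgroup of finite index in $\SL_n(A)$ is a congruence subgroup.
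    The completion is therefore a topological central extension of $\SL_n(\mathbb{A}_K^\infty)$ by $Z$, where $\mathbb{A}_K^\infty$ is the ring of adeles away from $\infty$.
    It has the same restriction to $\SL_n(K)$ as $G'$.
    The Baer difference of the two extensions is a topological central extension of $\SL_n(\mathbb{A}_K)$ which splits over $\SL_n(K)$.

    The kernel of $H^2(\SL_n(\mathbb{A}_K),\mathbb{R}/\Z)\to H^2(\SL_n(K),\mathbb{R}/\Z)$ is dual to the group $\F^\times$ of roots of unity of $K$ (\cite{moo}, \cite{pr}).
    Embed $Z$ in $\mathbb{R}/\Z$.
    This is injective on $H^2(G,-)$, because $G$ is perfect.
    Hence the class of $G'$ is killed by $q_0-1$.
    By Proposition \ref{prop:moore} (1), this means that $q-1$ divides $k(q_0-1)$.
\end{proof}

Next, let $A=\F_q[T]$, so that $q_0=q$.
Put $\eta=\theta_{A^n}$, and lift $\SL_n(A)$ to $\wG$ by $s_{A^n}$.
\begin{theorem}\label{thm:ring}
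    \begin{enumerate}[(1)]
        \item The factors $J_\theta^aj^b$, where $0\leq a<N$ and $b\in\Z$, represent each equivalence class of projective factors exactly once.
        \item We have $\eta^\flat\in C^\times h$.
        \item The modular forms for $\SL_n(A)$ and $J_\theta^aj^b$, with $0\leq a<N$, are exactly the $\eta^af_0$, where $f_0$ is a modular form of integral weight $b$.
    \end{enumerate}
    Consequently, if we identify $J_\theta^N$ with $j^Q$ by means of $\Phi$, the direct sum of all these spaces is the polynomial ring $C[g_1,\dots,g_{n-1},\eta]$.
\end{theorem}
\begin{proof}
    For $B=\varpi^{-m}\cO^n$, we have
    \begin{equation*}
        \vol(B\cap V_D)=\vol(B)\frac{1-q^{-1}}{1-q^{-n}}=\vol(B)\frac{q^{n-1}(q-1)}{N}.
    \end{equation*}
    For large $m$, the number $\vol(B)$ is a positive power of $q$.
    The number of lattice points in \eqref{eq:nu} is divisible by $q-1$.
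    Thus $\nu_{\Lambda_0}(D)$ generates $\frac1N\Z/\Z$, and (1) follows from Theorem \ref{thm:weights}.

    The function $\eta^\flat$ is a modular form of weight $Q$ without zeros.
    By Proposition \ref{prop:bbp} (3), it is a polynomial in $g_1,\dots,g_{n-1},h$.
    By the uniformization of Drinfeld modules and the transformation law of $h$, these functions take every value in $C^{n-1}\times C^\times$ on $\wO$.
    A polynomial without zeros on that set is a constant multiple of a power of $h$.
    Comparing weights gives (2).

    Since $\eta$ has no zeros, the invariant functions for $J_\theta^aj^b$ are the $\eta^af_0$, where $f_0$ is a weak modular form of weight $b$, restricted to $z_n=1$.
    By (2), such a function is modular if and only if $h^af_0^N$ is.
    This holds when $f_0$ is modular.
    Conversely, suppose that it holds.
    Then $(hf_0)^N=h^{N-a}\cdot h^af_0^N$ is modular, so $hf_0$ is modular by Proposition \ref{prop:bbp} (1).
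    Since $a<N$, the same equation shows that the prime element $h$ divides $hf_0$ in $C[g_1,\dots,g_{n-1},h]$.
    Hence $f_0$ is modular.
    This proves (3), and the last assertion follows from (2) and (3).
\end{proof}
\begin{remark}
    Let $n=2$.
    Gekeler's product formula \cite{gek88} expresses $h$, up to a constant, as $\tau\prod_af_a(\tau)^{q^2-1}$.
    Here $\tau$ is the parameter at the cusp, $a$ runs over the monic polynomials, and $f_a$ is the reciprocal of the Carlitz polynomial of $a$.
    Theorem \ref{thm:ring} (2) thus gives a global meaning to the formal expression $\tau^{1/(q^2-1)}\prod_af_a(\tau)$, the analogue of Dedekind's eta function.
    It is a section of a line bundle on which the metaplectic cover of degree $q-1$ acts.
\end{remark}

\begin{thebibliography}{99}
    \bibitem{and}G. W. Anderson, {\it Rank one elliptic $A$-modules and $A$-harmonic series}, Duke Math. J. {\bf 73} (1994), pp. 491--542.
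    \bibitem{ack}E. Arbarello, C. De Concini and V. G. Kac, {\it The infinite wedge representation and the reciprocity law for algebraic curves}, Proc. Sympos. Pure Math. {\bf 49}, Part 1 (1989), pp. 171--190.
    \bibitem{aw}K. Ardakov and S. Wadsley, {\it Equivariant line bundles with connection on the $p$-adic upper half plane}, preprint (2023).
    \bibitem{bms}H. Bass, J. Milnor and J.-P. Serre, {\it Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES {\bf 33} (1967), pp. 59--137.
    \bibitem{bbp}D. Basson, F. Breuer and R. Pink, {\it Drinfeld modular forms of arbitrary rank}, Mem. Amer. Math. Soc. {\bf 304} (2024).
    \bibitem{del}P. Deligne, {\it Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A {\bf 287} (1978), pp. 203--208.
    \bibitem{dri}V. G. Drinfeld, {\it Commutative subrings of certain noncommutative rings}, Funct. Anal. Appl. {\bf 11} (1977), pp. 9--12.
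    \bibitem{fvdp}J. Fresnel and M. van der Put, {\it Rigid analytic geometry and its applications}, Progress in Mathematics {\bf 218}, Birkh\"auser (2004).
    \bibitem{gek88}E.-U. Gekeler, {\it On the coefficients of Drinfeld modular forms}, Invent. Math. {\bf 93} (1988), pp. 667--700.
    \bibitem{gek97}E.-U. Gekeler, {\it On the Drinfeld discriminant function}, Compositio Math. {\bf 106} (1997), pp. 181--202.
    \bibitem{gek20}E.-U. Gekeler, {\it Invertible functions on nonarchimedean symmetric spaces}, Algebra Number Theory {\bf 14} (2020), pp. 2481--2504.
    \bibitem{goss}D. Goss, {\it $\pi$-adic Eisenstein series for function fields}, Compositio Math. {\bf 41} (1980), pp. 3--38.
    \bibitem{gossbook}D. Goss, {\it Basic structures of function field arithmetic}, Springer (1996).
    \bibitem{jun}D. Junger, {\it Cohomologie analytique des arrangements d'hyperplans}, Algebra Number Theory {\bf 17} (2023), pp. 1--43.
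    \bibitem{kaz}D. Kazhdan, {\it Connection of the dual space of a group with the structure of its closed subgroups}, Funct. Anal. Appl. {\bf 1} (1967), pp. 63--65.
    \bibitem{kp}D. Kazhdan and S. J. Patterson, {\it Metaplectic forms}, Publ. Math. IH\'ES {\bf 59} (1984), pp. 35--142.
    \bibitem{mat}H. Matsumoto, {\it Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 2} (1969), pp. 1--62.
    \bibitem{moo}C. C. Moore, {\it Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES {\bf 35} (1968), pp. 5--70.
    \bibitem{pw}M. Papikian and F.-T. Wei, {\it Drinfeld discriminant function and Fourier expansion of harmonic cochains}, Math. Ann. {\bf 388} (2024).
    \bibitem{pr}G. Prasad and A. S. Rapinchuk, {\it Computation of the metaplectic kernel}, Publ. Math. IH\'ES {\bf 84} (1996), pp. 91--187.
    \bibitem{rob}G. Robertson, {\it Invariant distributions on projective spaces over local fields}, Proc. Amer. Math. Soc. {\bf 139} (2011).
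    \bibitem{ss}J.-P. Serre and H. M. Stark, {\it Modular forms of weight $1/2$}, Lecture Notes in Mathematics {\bf 627}, Springer (1977), pp. 27--67.
    \bibitem{shi}G. Shimura, {\it On modular forms of half integral weight}, Ann. of Math. (2) {\bf 97} (1973), pp. 440--481.
    \bibitem{ste}R. Steinberg, {\it Representations of algebraic groups}, Nagoya Math. J. {\bf 22} (1963), pp. 33--56.
    \bibitem{tay}J. Taylor, {\it Equivariant vector bundles with connection on Drinfeld symmetric spaces}, arXiv:2406.14543 (2024).
    \bibitem{weil}A. Weil, {\it Sur certains groupes d'op\'erateurs unitaires}, Acta Math. {\bf 111} (1964), pp. 143--211.
\end{thebibliography}
\end{document}
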